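# Null controllability in periodic homogenization: the role of anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the heat equation with rapidly oscillating periodic coefficients, controlled from an arbitrary open set. López and Zuazua proved that in one space dimension the cost of null controls stays bounded as the period tends to zero. We answer the corresponding question in higher dimensions. The cost stays bounded in every dimension if the diffusion coefficient is a smooth scalar, and in dimension two for every smooth diffusion matrix. The density need only be measurable. The main tool is a Carleman estimate for the homogenized operator, shifted to a negative Sobolev norm in which the homogenization error can be absorbed. In contrast, in every dimension $d\ge3$ we construct a smooth periodic diffusion matrix for which the cost in a cube grows at least doubly exponentially.

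## 1. Introduction

Heat conduction in a finely structured composite is usually computed from a homogenized model. For control purposes one must know whether the composite itself can be brought to rest at a cost that does not depend on the fine scale. Homogenization theory does not decide this, since a null control must also remove the modes that oscillate faster than the medium. We show that the answer depends on the conformal structure of the periodic cell.

The rest of this section describes the problem and the results. Section 2 contains the stability estimates, and Section 3 turns them into uniformly bounded controls. In Section 4 we construct a medium for which no such controls exist.

### 1.1. Statement of the problem

Let $\Omega\subset\mathbb R^d$ be a bounded connected open set with smooth boundary, and let $\omega\subset\Omega$ be open and nonempty. Let $a$ be a smooth field of symmetric positive definite matrices, and let $\rho$ be a measurable function lying between two positive constants. Both are $2\pi$-periodic in each variable. With $a_\varepsilon=a(\cdot/\varepsilon)$ and $\rho_\varepsilon=\rho(\cdot/\varepsilon)$ we consider
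$$
\rho_\varepsilon\partial_t\theta-\operatorname{div}(a_\varepsilon\nabla\theta)=1_\omega f\ \text{ in }(0,T)\times\Omega,\qquad \theta|_{\partial\Omega}=0,\qquad\theta(0)=\theta_0. \tag{1}
$$
We also allow $\Omega$ to be a smooth proper subdomain of $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, in which case $1/\varepsilon\in\mathbb N$. The proofs are the same.

Let $\mathcal C_\varepsilon(T)\in(0,\infty]$ be the least constant such that every $\theta_0\in L^2(\Omega)$ can be driven to $\theta(T)=0$ by a control with $\|f\|_{L^2}\le\mathcal C_\varepsilon(T)\|\theta_0\|_{L^2}$. The problem is whether $\mathcal C_\varepsilon(T)$ stays bounded as $\varepsilon\to0$.

López and Zuazua [13] proved this for $d=1$, $a=1$ and $\rho\in W^{2,\infty}$. They control the low frequencies using a spectral gap, let the solution decay, and remove the rest with a Carleman estimate that is not uniform in $\varepsilon$. Alessandrini and Escauriaza [1] treated arbitrary measurable coefficients for $d=1$ using quasiconformal maps. Both methods are one-dimensional.

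To our knowledge the problem has remained open for all $d\ge2$, even for $a=I$; see [19] for background. In these dimensions uniform approximate controllability is known [18]. So are three-ball inequalities for periodic elliptic equations [2, 9], but these carry an additive remainder. For the wave equation, uniform controllability of a range of low frequencies is proved in [12].

### 1.2. Overview of results

We use the following condition on the periodic cell.

**(A)** There are a smooth diffeomorphism $X$ of $\mathbb R^d$ with $X-\mathrm{id}$ periodic, a smooth periodic function $\gamma>0$ and a constant positive definite matrix $a_0$ such that
$$
(\det DX)^{-1}DX\,a\,DX^{T}=(\gamma\circ X)\,a_0 .
$$

Every scalar $a$ satisfies (A). For $d=2$ every $a$ does. Indeed, by uniformization the torus with the metric $a^{-1}$ is conformal to a flat torus. We obtain $X$ by lifting this map to the plane and composing it with a linear map.

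Theorems 7 and 11 give the following.

- If (A) holds, then for all $\omega$, all $T>0$ and all small $\varepsilon$,
$$
\mathcal C_\varepsilon(T)\le\exp\big(C(1+T^{-8})\big). \tag{2}
$$
- For every $a$ there are controls, bounded uniformly in $\varepsilon$, such that
$$
\|\theta(T)\|\le C_T\exp(-T\varepsilon^{-3/2}/8)\|\theta_0\|. \tag{3}
$$
- For every $d\ge3$ there is a smooth periodic $a$ such that, with $\rho=1$ and for all $T>0$,
$$
\mathcal C_\varepsilon(T)\ge\exp(e^{c/\varepsilon})\qquad\text{for large }1/\varepsilon\in\mathbb N. \tag{4}
$$
Here $\Omega$ is the cube $(0,\pi)^d$ or the slab $(0,\pi)\times\mathbb T^{d-1}$, and $\omega$ is any open set at positive distance from the face $x_1=0$.

Thus the answer is positive for $d=2$, and in all dimensions for the equation of [13]. It is negative for general matrices when $d\ge3$. We do not claim that (A) is necessary or that the exponents in (2) and (3) are optimal.

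Our starting point is the method of Burman, Oksanen, Preuss and Zhao [5, Section 2.1]. They shift a Carleman estimate down the Sobolev scale so that it applies to finite element functions, whose residual is small only in $H^{-1}$. Earlier uses of such shifts include [4, 6]. We treat a solution of the oscillating equation in the same way, as an approximate solution of the homogenized equation. Its residual is of order $\varepsilon^2$ in a sufficiently weak norm. This gives a Carleman estimate for parameters up to $\varepsilon^{-4/5}$. The same exponent occurs in the transfer principle of Lü and Wang [14] for numerical schemes. At higher frequencies we use (A) and the classical $2/3$ power law for bounded potentials, cf. [15].

The counterexample uses the mode switching mechanism of Pliś and Miller [16, 17], see also [7]. Krymskii, Logunov and Pagano [10] used this mechanism to obtain doubly exponential decay in a cylinder with non-periodic $C^1$ coefficients. The new difficulty here is periodicity: one smooth perturbation of the cell must perform infinitely many different switches.

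## 2. Stability results

We write $A\lesssim B$ for $A\le CB$ and $A\asymp B$ for a two-sided bound. Constants do not depend on $\varepsilon$, $\tau$ or $K$.

### 2.1. A shifted Carleman estimate

The following estimate is classical [8]. We recall the proof because the dependence of the constants matters.

**Lemma 1.** *Let $O$ be a smooth open set with outer normal $n$, and let $N$ be open. On $N\cap\overline O$ let $b$ be a symmetric uniformly positive matrix field and $\phi$ a real function, both bounded in $C^4$, with $|\nabla\phi|\ge c>0$. Assume $b\nabla\phi\cdot n\le0$ on $N\cap\partial O$. There are $\lambda,\tau_0,C$, depending only on these bounds, such that for $\varphi=e^{\lambda\phi}$ and $\tau\ge\tau_0$,*
$$
\tau^{3/2}\|e^{\tau\varphi}u\|+\tau^{1/2}\|e^{\tau\varphi}\nabla u\|\le C\|e^{\tau\varphi}\operatorname{div}(b\nabla u)\| \tag{5}
$$
*for all $u\in H^2\cap H^1_0(O)$ with compact support in $N\cap\overline O$.*

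*Proof.* First order terms can be absorbed, so we may work with the Laplacian of the metric $g=b^{-1}$. Put $w=e^{\tau\varphi}u$, $\varsigma=\lambda^2\varphi|\nabla\phi|^2$ and
$$
S_1=\Delta+\tau^2|\nabla\varphi|^2,\qquad S_2=-2\tau\nabla\varphi\cdot\nabla-\tau(\Delta\varphi+\varsigma).
$$
Then $e^{\tau\varphi}\Delta u=S_1w+S_2w+\tau\varsigma w$. Integration by parts gives
$$
\begin{aligned}
(S_1w,S_2w)={}&\tau\int(2\nabla^2\varphi+\varsigma g)(\nabla w,\nabla w)+\tau^3\int(2\nabla^2\varphi-\varsigma g)(\nabla\varphi,\nabla\varphi)\,w^2\\
&-\tau\int_{\partial O}\partial_n\varphi\,|\partial_nw|^2+O(\tau)\|w\|^2 .
\end{aligned}
$$
The boundary term is nonnegative. Since $\nabla^2\varphi=\lambda^2\varphi\,d\phi\otimes d\phi+\lambda\varphi\nabla^2\phi$, for large $\lambda$ the first two terms dominate $\tau\|\nabla w\|^2+\tau^3\|w\|^2$. The remaining terms are absorbed for large $\tau$. ∎

Set $\Lambda=(1-\tau^{-2}\Delta)^{1/2}$ and $\|w\|_s=\|\Lambda^sw\|$. Let $\bar P$ be a homogeneous second order elliptic operator with constant real coefficients. Let $\varphi$ be a smooth weight given by Lemma 1 on a bounded set $N$, with $O$ the whole space. We may assume that all derivatives of $\varphi$ are globally bounded. Put $\bar P_\tau=e^{\tau\varphi}\bar Pe^{-\tau\varphi}$ and fix a compact set $N'\subset N$.

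**Lemma 2.** *For large $\tau$ and $w\in H^1$ supported in $N'$, we have $\tau^{3/2}\|w\|_{-4}\lesssim\|\bar P_\tau w\|_{-5}$.*

*Proof.* We argue as in [5, Lemma 1]. Take $\chi\in C_0^\infty(N)$ equal to one near $N'$. The semiclassical calculus with parameter $1/\tau$ gives
$$
\|(1-\chi)\Lambda^{-5}w\|_1\lesssim\tau^{-1}\|w\|_{-4},\qquad\|[\bar P_\tau,\chi\Lambda^{-5}]w\|\lesssim\tau\|w\|_{-4}.
$$
Applying (5) to $e^{-\tau\varphi}\chi\Lambda^{-5}w$ yields $\tau^{3/2}\|w\|_{-4}\lesssim\|\bar P_\tau w\|_{-5}+\tau\|w\|_{-4}$. The last term is absorbed. ∎

### 2.2. Transfer to oscillating coefficients

We add a variable $s\in\mathbb R$ and put
$$
\mathbf a=\operatorname{diag}(\rho,a),\qquad P_\varepsilon=\operatorname{div}_{s,x}(\mathbf a_\varepsilon\nabla_{s,x})=\rho_\varepsilon\partial_s^2+\operatorname{div}(a_\varepsilon\nabla).
$$
We need the usual two-scale expansion [3], applied to test functions.

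**Lemma 3.** *There are homogeneous polynomials $\chi_0=1,\chi_1,\chi_2,\chi_3,r_4,r_5$ in $\xi\in\mathbb R^{1+d}$, of the indicated degrees, and a positive definite quadratic form $p_2$, with the following properties. The coefficients of $\chi_m$ are periodic and Lipschitz, and those of $r_m$ are periodic and bounded. For smooth $z$, the function $z_\varepsilon=\sum_{m\le3}\chi_m(x/\varepsilon,\varepsilon\partial)z$ satisfies*
$$
P_\varepsilon z_\varepsilon=p_2(\partial)z+\varepsilon^2r_4(x/\varepsilon,\partial)z+\varepsilon^3r_5(x/\varepsilon,\partial)z. \tag{6}
$$

*Proof.* Write $\langle\cdot\rangle$ for the cell average and set $\chi_{-1}=0$. For $m=1,2,3$ let $\chi_m$ be the periodic solution, independent of $s$ and of mean zero, of
$$
\nabla\cdot\mathbf a(\nabla\chi_m+\xi\chi_{m-1})+\xi\cdot\mathbf a(\nabla\chi_{m-1}+\xi\chi_{m-2})=p_m(\xi), \tag{7}
$$
where $p_m$ is the average of the second term. No derivative falls on $\rho$. By induction $\operatorname{div}(a\nabla\chi_m)$ is bounded, so $\chi_m$ is Lipschitz.

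We have $p_1=0$ and $p_2=\langle\mathbf a(\xi+\nabla\chi_1)\cdot(\xi+\nabla\chi_1)\rangle\gtrsim|\xi|^2$. Testing the first equation with $\chi_2$ and the second with $\chi_1$ gives
$$
-\langle\mathbf a\xi\cdot\nabla\chi_2\rangle=\langle\mathbf a\nabla\chi_1\cdot\nabla\chi_2\rangle=\langle\chi_1\,\mathbf a\xi\cdot\xi\rangle ,
$$
so $p_3=0$. Hence $(\nabla+\xi)\cdot\mathbf a(\nabla+\xi)\sum\chi_m=p_2+r_4+r_5$, where
$$
r_4=\nabla\cdot(\mathbf a\xi\chi_3)+\xi\cdot\mathbf a(\nabla\chi_3+\xi\chi_2),\qquad r_5=\chi_3\,\mathbf a\xi\cdot\xi .
$$
Substituting $\xi=\varepsilon\partial$ gives (6). ∎

**Proposition 4.** *Let $\varphi$ and $N'$ be as in Lemma 2 for $\bar P=p_2(\partial)$. There are $\tau_0,c_0>0$ with the following property. If $u\in H^1$ and $f,F\in L^2$ are supported in $N'$ and $P_\varepsilon u=f+\operatorname{div}F$, then*
$$
\tau^{3/2}\|e^{\tau\varphi}u\|\lesssim\|e^{\tau\varphi}f\|+\tau\|e^{\tau\varphi}F\|,\qquad\tau_0\le\tau\le c_0\varepsilon^{-4/5}. \tag{8}
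$$

*Proof.* Call the right-hand side $D$ and put $w=e^{\tau\varphi}u$. Let $z=e^{\tau\varphi}\psi$ with $\psi\in C_0^\infty$. Since $\tau\varepsilon\le1$,
$$
\|e^{-\tau\varphi}z_\varepsilon\|+\tau^{-1}\|e^{-\tau\varphi}\nabla z_\varepsilon\|\lesssim\|\psi\|_4 .
$$
By (6),
$$
(\bar P_\tau w,\psi)=(u,\bar Pz)=(f,z_\varepsilon)-(F,\nabla z_\varepsilon)-(u,\varepsilon^2r_4z+\varepsilon^3r_5z).
$$
Therefore $\|\bar P_\tau w\|_{-5}\lesssim D+\varepsilon^2\tau^4\|w\|$.

Testing the equation with $e^{2\tau\varphi}u$ gives $\|w\|_1\lesssim\|w\|+\tau^{-2}D$. Now combine Lemma 2 with the inequality $\|w\|\le\delta\|w\|_1+\delta^{-4}\|w\|_{-4}$ for a small fixed $\delta$. We obtain
$$
\|w\|\lesssim\tau^{-3/2}D+\varepsilon^2\tau^{5/2}\|w\| .
$$
The last term is absorbed if $c_0$ is small. ∎

### 2.3. Stability on finite dimensional spaces

From now on $L^2$-norms on $\Omega$ are taken with the density $\rho_\varepsilon$. The Dirichlet operator $A=-\rho_\varepsilon^{-1}\operatorname{div}(a_\varepsilon\nabla)$ is then self-adjoint and positive. Let $\mathcal V_K$ be the span of its eigenfunctions with eigenvalue at most $K^2$. For $v\in\mathcal V_K$ put
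$$
v_j=(2K^2)^{-j}A^jv,\qquad\mathbf v=(v_j)_{j\ge0},
$$
and regard $\mathbf v$ as a function with values in $\ell^2$. Then $\|v_j\|\le2^{-j}\|v\|$ and $\|\nabla\mathbf v\|\lesssim K\|\mathbf v\|$. Moreover $|A\mathbf v|\le2K^2|\mathbf v|$ pointwise.

**Proposition 5.** *There are $K_0,\varepsilon_0,C>0$ such that, for $K\ge K_0$ and $\varepsilon\le\varepsilon_0$,*
$$
\|v\|\le e^{CK^{16/9}}\|\mathbf v\|_\omega,\qquad v\in\mathcal V_K, \tag{9}
$$
*provided that $K\le\varepsilon^{-3/4}$ or that (A) holds.*

*Proof.* Fix a nonempty open set $\omega_0\Subset\omega$. By [8, Lemma 1.1] there is a smooth $\phi$ with $0<\phi\le1$ in $\Omega$, $\phi=0$ on $\partial\Omega$ and $\nabla\phi\ne0$ on $\overline\Omega\setminus\omega_0$. We extend it smoothly. Its level sets below are taken in $\Omega$.

Let $\eta_0$ vanish near $\overline{\omega_0}$, with $1-\eta_0\in C_0^\infty(\omega)$. For small $r>0$ let $\eta_r=\eta(\phi/r)$, where $\eta=0$ on $(-\infty,1/2]$ and $\eta=1$ on $[1,\infty)$. Caccioppoli's inequality gives
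$$
\|\nabla\mathbf v\|_{\operatorname{supp}\nabla\eta_0}\lesssim K\|\mathbf v\|_\omega. \tag{10}
$$

*Case 1: $K\le\varepsilon^{-3/4}$.* Let
$$
U(s)=\cosh(s\sqrt A)v=\sum_j\frac{(2K^2s^2)^j}{(2j)!}\,v_j,\qquad|s|\le3 .
$$
Then $P_\varepsilon U=0$, $\|U(s)\|\ge\|v\|$ and $\|U(s)\|+\|\partial_sU(s)\|\lesssim e^{4K}\|v\|$. We use Proposition 4 with
$$
\varphi=e^{\lambda(\phi(x)-s^2)},\qquad N'=[-3,3]\times(\overline\Omega\setminus\omega_0),\qquad\tau=c_0K^{16/15}\le c_0\varepsilon^{-4/5}.
$$

Since $U(s)\in\mathcal V_K$, Hardy's inequality gives $\|U(s)\|_{\{\phi<2r\}}\lesssim rK\|U(s)\|$. We take $r=c/K$ with $c$ small, so that $\|U(s)\|\le2\|U(s)\|_{\{\phi\ge2r\}}$. For fixed $s$, the values of $\varphi$ on $\{\phi\ge2r\}$ exceed those on $\{\phi\le r\}$ by at least a multiple of $r$. Hence
$$
\big\|e^{\tau\varphi}\big(K|U(s)|+|\nabla_xU(s)|\big)\big\|_{\{\phi\le r\}}\lesssim Ke^{-c\tau r}\|e^{\tau\varphi}U(s)\|. \tag{11}
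$$

Let $\zeta\in C_0^\infty(-3,3)$ equal one on $[-2,2]$, and put $\chi=\zeta(s)\eta_0\eta_r$. Then
$$
P_\varepsilon(\chi U)=\mathbf a_\varepsilon\nabla\chi\cdot\nabla U+\operatorname{div}(U\mathbf a_\varepsilon\nabla\chi).
$$
Apply (8) to $\chi U$. The terms coming from $\eta_r$ are bounded by (11), and those coming from $\eta_0$ by (10) and the series for $U$. On the support of $\zeta'$ we have $\varphi\le e^{-3\lambda}$. For $I=\|e^{\tau\varphi}\zeta U\|$ this gives
$$
I\lesssim\tau^2e^{-c\tau r}I+e^{\tau e^{-3\lambda}+4K}\|v\|+e^{C\tau}\|\mathbf v\|_\omega .
$$
Here $\tau r\asymp\tau/K\asymp K^{1/15}$ and $I\ge e^{\tau e^{-\lambda}}\|v\|$. For large $K_0$ the first two terms are absorbed, and (9) follows.

*Case 2: $K>\varepsilon^{-3/4}$ and (A) holds.* Take $\tau=MK^{16/9}$ with $M$ large. Then
$$
\tau^{3/2}\ge M^{3/2}\max(K^2,\varepsilon^{-2}),\qquad\tau\varepsilon\ge M\max\big(K^{4/9},(K\varepsilon)^{4/3}\big). \tag{12}
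$$

The map $X_\varepsilon(x)=\varepsilon X(x/\varepsilon)=x+O(\varepsilon)$ is uniformly bi-Lipschitz. Up to its Jacobian, it transforms $\operatorname{div}(a_\varepsilon\nabla)$ into
$$
\operatorname{div}(\gamma_\varepsilon a_0\nabla)=\gamma_\varepsilon^{1/2}\big(\operatorname{div}(a_0\nabla)-Q_\varepsilon\big)\gamma_\varepsilon^{1/2},\qquad|Q_\varepsilon|\lesssim\varepsilon^{-2}.
$$
Let $\varphi=e^{\lambda\phi}$ be given by Lemma 1 for $b=a_0$ near $\overline\Omega\setminus\omega_0$, and put $\varphi_\varepsilon=\varphi\circ X_\varepsilon$. By (12) the potential $Q_\varepsilon$ is absorbed. For small $\varepsilon$ we get
$$
\tau^{3/2}\|e^{\tau\varphi_\varepsilon}u\|\lesssim\|e^{\tau\varphi_\varepsilon}Au\| \tag{13}
$$
for all $u\in H^2$ with compact support in $\Omega\setminus\omega_0$.

Since $\varphi_\varepsilon=\varphi+O(\varepsilon)$, we can take $r=R\varepsilon$, with $R$ large and fixed, so that
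$$
\inf_{\{\phi\ge2r\}}\varphi_\varepsilon\ge\sup_{\{\phi\le r\}}\varphi_\varepsilon+\varepsilon. \tag{14}
$$
In place of Hardy's inequality we claim that
$$
\|\mathbf v\|\le e^{C(1+K\varepsilon)^{4/3}}\|\mathbf v\|_{\{\phi\ge2r\}}. \tag{15}
$$
To see this, pass to the variable $y=x/\varepsilon$. The matrix $a(y)$ and the function $\phi(\varepsilon y)/\varepsilon$ satisfy the hypotheses of Lemma 1 on $\{\phi<5r\}$, uniformly in $\varepsilon$. Multiply each $v_j$ by a cutoff that equals one for $\phi\le3r$ and zero for $\phi\ge4r$. Apply (5) with parameter $C(1+K\varepsilon)^{4/3}$ and sum the squares over $j$. The term $|\operatorname{div}_y(a\nabla_y\mathbf v)|\lesssim(K\varepsilon)^2|\mathbf v|$ is absorbed. By Caccioppoli's inequality the commutator has norm at most $C(1+K\varepsilon)\|\mathbf v\|_{\{\phi\ge2r\}}$. This proves (15).

Now apply (13) to $\eta_0\eta_rv_j$ and sum over $j$. With $I=\|e^{\tau\varphi_\varepsilon}\mathbf v\|$, the estimates (10), (14) and (15) give
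$$
I\lesssim\Big(\tau^{-3/2}K^2+K^3e^{C(1+K\varepsilon)^{4/3}-\tau\varepsilon}\Big)I+e^{C\tau}\|\mathbf v\|_\omega .
$$
By (12) the bracket is small for large $M$. Since $I\ge\|v\|$, this proves (9). ∎

## 3. Construction of the controls

The right-hand side of (9) involves the time derivatives of $e^{-tA}v$ on $\omega$. Analyticity in time allows us to remove them.

**Lemma 6.** *Under the assumptions of Proposition 5 there is $T_K\asymp K^{-2/9}$ such that*
$$
\|v\|\le e^{CK^{16/9}}\|e^{-tA}v\|_{L^2((0,T_K)\times\omega)},\qquad v\in\mathcal V_K. \tag{16}
$$

*Proof.* Let $\mathcal O$ be the norm on the right. Since $\|v_j\|\le2^{-j}\|v\|$, we can truncate (9) at an integer $n\asymp K^{16/9}$:
$$
\|v\|\le e^{Cn}\sum_{j\le n}\|v_j\|_\omega .
$$
Put $T_K=(n+1)/K^2$ and $G(t)=\int_0^t(e^{-t'A}v)|_\omega\,dt'$. This function is entire. It satisfies $\|G\|\lesssim e^{2n}\|v\|$ for $|t|\le2T_K$, and $\|G\|\lesssim\mathcal O$ on $[0,T_K]$. The two-constants theorem in the slit disc gives an absolute constant $\delta>0$ with
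$$
\max_{|t|=T_K}\|G\|\le e^{Cn}\|v\|^{1-\delta}\mathcal O^\delta .
$$
For $j\le n$, Cauchy's inequality yields
$$
\|A^jv\|_\omega\le(j+1)!\,T_K^{-j-1}\max_{|t|=T_K}\|G\|\le K^{2j+2}\max_{|t|=T_K}\|G\| .
$$
Hence $\|v\|\le e^{Cn}\|v\|^{1-\delta}\mathcal O^\delta$, which is (16). ∎

We can now prove the first main result.

**Theorem 7.** *There are $\varepsilon_0,C>0$, depending only on $\Omega,\omega,a,\rho$, such that the following holds for $\varepsilon\le\varepsilon_0$ and $T>0$.*

*(a) If (A) holds, in particular if $a$ is scalar or $d=2$, then (2) holds.*

*(b) For every $a$ and every $\theta_0$ there is a control with $\|f\|\le e^{C(1+T^{-8})}\|\theta_0\|$ such that (3) holds, with $C_T$ independent of $\varepsilon$.*

*Proof.* We use the iteration of Lebeau and Robbiano [11]. By duality, (16) provides a control on an interval of length $T_K$ that makes the state orthogonal to $\mathcal V_K$. Both the control and the final state have norm at most $e^{C_1K^{16/9}}$ times that of the initial state. We then let the solution evolve freely for a time $6C_1K^{-2/9}$. The whole step multiplies the norm of the state by at most $e^{-5C_1K^{16/9}}$.

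Perform these steps successively with $K_i=2^{i-1}K_1$. Their total duration is at most $CK_1^{-2/9}$. This is at most $T/2$ for $K_1=\max(K_0,C'T^{-9/2})$ with $C'$ large. Since $K_{i+1}^{16/9}\le4K_i^{16/9}$, the control in step $i+1$ has norm at most $e^{-C_1K_i^{16/9}}\|\theta_0\|$. The total cost is therefore at most $Ce^{C_1K_1^{16/9}}\|\theta_0\|$, and the state tends to zero. This proves (a).

For (b), stop after the last step with $K_i\le\varepsilon^{-3/4}$. The state is then orthogonal to $\mathcal V_K$ with $K=\varepsilon^{-3/4}/2$, and free decay over the remaining time gives (3). If already $K_1>\varepsilon^{-3/4}$, take $f=0$ and $C_T=e^{TK_1^2/8}$. ∎

## 4. Loss of stability in anisotropic media

We construct a solution of a periodic equation that vanishes on the boundary of a half-space and decays doubly exponentially away from it. The coordinates in $\mathbb R^3$ are $(x,y,z)$, and $h>0$ is a small parameter. Until $h$ is fixed, constants do not depend on $h$ or on the indices $m,k,l$.

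### 4.1. A layered medium

Let $b(x)$ be smooth and $2$-periodic, equal to $1$ on $[-\frac14,\frac14]$, equal to $9$ on $[\frac34,\frac54]$, and strictly monotone in between. Let $W\in C_0^\infty(0,5)$ satisfy $0\le W\le13$, with $W=13$ on a closed interval of length $\pi$. Put $\rho_0(x)=1+W((x-\frac16)/h)$ on $[0,2]$ and extend it periodically. We call the intervals $[\frac16,\frac16+5h]+2\mathbb Z$ the *wells*. They serve only to produce the Dirichlet condition. Define
$$
L=-h^2\partial_x^2-b(x)\partial_y^2-b(x+1)\part_z^2-\rho_0(x),
$$
where $\part_z=\partial_z$.

We use only the modes $e_{kl}=\sin ky\,\sin lz$ with $k,l\ge1$ and $k+l$ odd. On such a mode $L$ acts as $-h^2\partial_x^2+V_{kl}$, where
$$
V_{kl}=b(x)k^2+b(x+1)l^2-\rho_0(x).
$$
We have $V_{kl}\asymp(k+l)^2$ everywhere, except for $V_{21}$ in a well. There $V_{21}=12-W\ge-1$.

**Lemma 8.** *On $[x_-,x_+]$ let $V=\kappa^2$, where $\kappa\asymp\nu\ge1$ and $\int|\kappa'|\lesssim\nu$. Put $S(x)=\int_{x_-}^x\kappa$. For small $h$ the equation $h^2f''=Vf$ has solutions $f^\pm$ with $f^+(x_-)=0$ and*
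$$
|f^\pm|+h\nu^{-1}|(f^\pm)'|\lesssim e^{\pm S/h},\qquad\mathcal W:=h^2\big((f^+)'f^--f^+(f^-)'\big)\asymp h\nu .
$$
*Moreover $f^-\asymp e^{-S/h}$ everywhere, and $f^+\asymp e^{S/h}$ for $x\ge x_-+\frac1{20}$.*

*Proof.* Solve $hp'=\kappa^2-p^2$ with $p(x_-)=\kappa(x_-)$. Then $\min\kappa\le p\le\max\kappa$. The identity
$$
h(p-\kappa)'=-(p+\kappa)(p-\kappa)-h\kappa'
$$
gives $\int|p-\kappa|\lesssim h$. Thus $\tilde f=\exp(h^{-1}\int_{x_-}^xp)$ is a solution with $\tilde f\asymp e^{S/h}$ and $h\tilde f'\asymp\nu\tilde f$. The same argument started at $x_+$ gives $f^-$, which we normalize by $f^-(x_-)=1$. Take $f^+=\tilde f-f^-$ and evaluate $\mathcal W$ at $x_-$. ∎

For $m\ge0$ let $n_m=2^{m+1}$. The $m$-th *leading mode* $e_m$ is $e_{n_m,1}$ for even $m$ and $e_{1,n_m}$ for odd $m$. Denote its potential by $V_m$ and put $\kappa_m=\max(V_m,0)^{1/2}$. It will be used on the interval
$$
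J_m=[m-\tfrac18,m+\tfrac98]\quad(m\ge1),\qquad J_0=[x_0,\tfrac98].
$$

To define $x_0$, take the solution $f^-$ for $V_0$ on $[\frac16+5h,\frac98]$ and continue it to the left. Since $V_0=-1$ on an interval of length $\pi h$, it has a zero in the well. Let $x_0$ be its largest zero and call this solution $f_0$.

Define weights by $hw_m'=-\kappa_mw_m$, with $w_0(x_0)=1$ and $w_{m+1}(m+1)=w_m(m+1)$. For $m\ge1$ let $f_m\asymp w_m$ be a multiple of $f^-$ for $V_m$ on $J_m$. We also have $f_0\asymp w_0$ to the right of the well. Across the well $(f_0,hf_0')$ stays bounded, by Gronwall's inequality. The functions $u_m^0=f_me_m$ satisfy $Lu_m^0=0$.

For $|x-(m+1)|\le\frac18$ we have $V_m-V_{m+1}=5n_m^2-8\ge3n_m^2$. So $e_{m+1}$ decays more slowly there than $e_m$, although its frequency is twice as large. Consequently
$$
\frac{w_m}{w_{m+1}}(m+1+t)=\frac{w_{m+1}}{w_m}(m+1-t)\le e^{-cn_m/h},\qquad\tfrac1{16}\le t\le\tfrac18. \tag{17}
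$$

Formulas below are written for even $m$. For odd $m$ one exchanges $(y,k)$ with $(z,l)$ and $b(x)$ with $b(x+1)$. The intervals $J_m$ with $m$ odd contain no well.

### 4.2. The linearized problem

Put $\mu_{mkl}=2^{|k-n_m|+l-1}$. For series $g=\sum g_{kl}(x)e_{kl}$ on $J_m$ we define Banach spaces by the norms
$$
\|g\|_{X_m}=\sum_{k,l}\mu_{mkl}\sup_{J_m}\frac{|g_{kl}|+hn_m^{-1}|g_{kl}'|}{w_m},\qquad
\|g\|_{Y_m}=\sum_{k,l}\mu_{mkl}\int_{J_m}\frac{|g_{kl}|}{w_m},
$$
with $g_{kl}\in C^1$ and $g_{kl}\in L^1$, respectively. Let $X$ and $Y$ be the $\ell^1$-sums of these spaces over $m$. Note that $\|u_m^0\|_{X_m}\lesssim1$.

The perturbations of $\rho_0$ are series $q=\sum q_{ji}(x)\cos jy\cos iz$, with $i,j\ge0$, $i+j$ even and $q_{ji}$ real and $2$-periodic. We set $\|q\|_Q=\sum2^{i+j}\int_0^2|q_{ji}|$. The product formulas for sines and cosines give
$$
\|qg\|_{Y_m}\le\|q\|_Q\|g\|_{X_m}. \tag{18}
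$$

The next lemma says that one periodic $q$ removes the obstructions on all the intervals $J_m$ at once.

**Lemma 9.** *For small $h$ there is a linear map $Y\ni F\mapsto(q,g)$ such that $g_0(x_0,\cdot)=0$ and*
$$
Lg_m=qu_m^0+F_m\quad\text{on }J_m\times\mathbb R^2,\qquad m\ge0. \tag{19}
$$
*It satisfies $\|q\|_Q+h\|g\|_X\lesssim\|F\|_Y$ and $\|q\|_{C^r}\le C_rh^{-r-1}\|F\|_Y$ for every $r\ge0$.*

*Proof. Step 1: classification of modes.* We have
$$
V_{kl}-V_m=b(x+1)\big[l^2-1-B(x)(n_m^2-k^2)\big],\qquad B(x)=\frac{b(x)}{b(x+1)}, \tag{20}
$$
and $B$ increases from $\frac19$ to $9$ on $J_m$. Call an index $\alpha=(m,k,l)$ *slow* if $V_{kl}\le V_m$ on $J_m$. Among the other indices, call $\alpha$ *fast* if $V_{kl}\ge V_m$ on $J_m$, and *crossing* otherwise. An index is crossing exactly when $k<n_m$ and
$$
B_\alpha:=\frac{l^2-1}{n_m^2-k^2}\in\big(\tfrac19,9\big).
$$
In that case (20) changes sign once, from positive to negative, at a point $x_\alpha\in(m+\frac14,m+\frac34)$. Moreover
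$$
k+l\asymp n_m,\qquad l\ge\max(2,\sqrt{n_m}/3). \tag{21}
$$
For $m=0$ the only slow index is $\alpha_0=(0,2,1)$, because $k+l$ is odd.

*Step 2: the ordinary differential equations.* We seek a solution of $-h^2g''+V_{kl}g=H$ on $J_m=[x_-,x_+]$ with
$$
\sup\frac{|g|+hn_m^{-1}|g'|}{w_m}\lesssim\frac1{hn_m}\int\frac{|H|}{w_m}, \tag{22}
$$
and with $g(x_0)=0$ if $m=0$.

Lemma 8 applies to fast and crossing indices, with $\nu=k+l\gtrsim n_m$. For these we take
$$
g(x)=\frac1{\mathcal W}\Big(f^-(x)\int_{x_-}^xf^+H+f^+(x)\int_x^{x_+}f^-H\Big).
$$
Then $g(x_-)=0$. The second term obeys (22) because $w_m$ is nonincreasing. The first term does so at every $x$ such that $\kappa\ge\kappa_m$ on $[x_-,x]$. This covers fast indices, and crossing indices for $x\le x_\alpha$.

For a crossing index we impose the condition $\int_{J_m}f^+H=0$. For $x>x_\alpha$ we may then replace $\int_{x_-}^x$ by $-\int_x^{x_+}$. Since $\kappa\le\kappa_m$ on $[x,x_+]$, we again obtain (22).

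For a slow index we solve with zero Cauchy data at $x_+$. If $m\ge1$, then $|V_{kl}|\le V_m$. Picard iteration shows that the Volterra kernel $\Gamma(x,t)$ and its $x$-derivative are dominated in modulus by those for $V_m$. Lemma 8 therefore gives
$$
n_m|\Gamma(x,t)|+h|\partial_x\Gamma(x,t)|\lesssim h^{-1}w_m(x)/w_m(t),\qquad x\le t,
$$
and (22) follows. For $\alpha_0$ the same bound holds, by Lemma 8 outside the well and Gronwall's inequality inside it. Green's identity shows that in this case $g(x_0)=0$ if and only if $\int_{J_0}f_0H=0$.

*Step 3: the moment conditions.* Let $\mathcal I$ consist of $\alpha_0$ and the crossing indices. For $\alpha_0$ we set $f^+=f_0$ and $x_{\alpha_0}=\frac16+6h$. For $\alpha=(m,k,l)\in\mathcal I$ let $\beta_\alpha\ge0$ be a standard smooth bump of integral one, centred at $x_\alpha$ with half-width $h/n_m$, and extended $2$-periodically. For a family $H=(H_m)$ define
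$$
\ell_\alpha(H)=\int_{J_m}f^+H_{m,kl}\Big/\int_{J_m}f^+\beta_\alpha f_m .
$$
The conditions of Step 2 are $\ell_\alpha(H)=0$ for $\alpha\in\mathcal I$. For a crossing index, Lemma 8 and the sign of (20) give
$$
|\ell_\alpha(H)|\lesssim\int_{J_m}\exp\Big(-\frac1h\Big|\int_{x_\alpha}^x|\kappa-\kappa_m|\Big|\Big)\frac{|H_{m,kl}|}{w_m}\,dx. \tag{23}
$$
For $\alpha_0$ the same bound holds without the exponential. Hence $\sum_{\mathcal I}\mu_\alpha|\ell_\alpha(F)|\lesssim\|F\|_Y$.

Put $q_{\alpha_0}=\beta_{\alpha_0}(x)$. For a crossing index put
$$
q_\alpha=2\beta_\alpha(x)\cos(jy)\,\frac{\sin lz}{\sin z},\qquad j=n_m-k .
$$
The quotient is the sum of $\cos iz$ over $|i|\le l-1$, $i\equiv l-1 \pmod 2$. So $q_\alpha$ has the required parity, and $\|q_\alpha\|_Q\lesssim\mu_\alpha$. We claim that
$$
\ell_\alpha(q_\alpha u^0)=1,\qquad\sum_{\alpha'\ne\alpha}\mu_{\alpha'}|\ell_{\alpha'}(q_\alpha u^0)|\lesssim e^{-c/h}\mu_\alpha. \tag{24}
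$$

If $m'$ and $m$ have opposite parity, then $\beta_\alpha$ vanishes on $J_{m'}$. Multiplication by $q_{\alpha_0}$ preserves the leading modes, which are never crossing. This proves (24) for $\alpha_0$.

Now let $\alpha$ be crossing and $m'\equiv m \pmod 2$. Then
$$
q_\alpha u_{m'}^0=\beta_\alpha f_{m'}\big[\sin(n_{m'}-j)y+\sin(n_{m'}+j)y\big]\sin lz .
$$
The second mode is fast. For $m'=m$ the first mode gives $\ell_\alpha(q_\alpha u^0)=1$. For $m'\ne m$ it contributes only if $\alpha'=(m',|n_{m'}-j|,l)$ is crossing. In that case $0<j<2n_{m'}$, $\mu_{\alpha'}\le\mu_\alpha$, and
$$
\frac{B_{\alpha'}}{B_\alpha}=\frac{2n_m-j}{2n_{m'}-j}.
$$
This ratio is at most $n_m/n_{m'}\le\frac14$ if $m'>m$, and at least $n_m/n_{m'}\ge4$ if $m'<m$. It also lies in $(\frac1{81},81)$. Thus $|m-m'|\le6$ and $|B_\alpha-B_{\alpha'}|\ge\frac13$.

By (20) and (21), the function $\kappa$ belonging to $\alpha'$ satisfies $|\kappa-\kappa_{m'}|\gtrsim|B-B_{\alpha'}|$ outside the wells. Since $B$ is Lipschitz, the inner integral in (23) for $\alpha'$ is bounded below by a positive constant on the support of $\beta_\alpha$. This proves (24).

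*Step 4: conclusion.* By (24), the matrix $\big(\ell_{\alpha'}(q_\alpha u^0)\big)$ equals $\mathrm{Id}+O(e^{-c/h})$ on $\ell^1(\mathcal I,\mu)$. A Neumann series gives $q=\sum c_\alpha q_\alpha$ with
$$
\ell_\alpha(qu^0+F)=0\quad(\alpha\in\mathcal I),\qquad\sum\mu_\alpha|c_\alpha|\lesssim\|F\|_Y .
$$
Step 2 now solves (19), and by (18),
$$
\|g\|_X\lesssim\sum_m(hn_m)^{-1}\big(\|q\|_Q+\|F_m\|_{Y_m}\big)\lesssim h^{-1}\|F\|_Y .
$$
Finally, (21) gives $\mu_\alpha\gtrsim2^{\sqrt{n_m}/3}$. Therefore
$$
\|q_\alpha\|_{C^r}\le C_rh^{-r-1}n_m^{r+2}\le C_r'h^{-r-1}\mu_\alpha ,
$$
which yields the $C^r$ bounds. ∎

### 4.3. A solution with doubly exponential decay

**Proposition 10.** *There are a smooth, symmetric, positive definite, $2\pi$-periodic matrix field $a$ on $\mathbb R^3$, a number $E>0$ and a smooth real function $u\ne0$ on $\{x\ge0\}$ such that*
$$
-\operatorname{div}(a\nabla u)=Eu,\qquad|u|+|\nabla u|\le C\exp(-ce^{cx}).
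$$
*The function $u$ is $2\pi$-periodic in $y$ and $z$. It vanishes for $x=0$, for $y\in\pi\mathbb Z$ and for $z\in\pi\mathbb Z$.*

*Proof.* For $m\ge1$ let $\zeta_m(x)$ be translates of one cutoff, supported in the interior of $J_m$ and equal to one on $[m-\frac1{16},m+\frac{17}{16}]$. Let $\zeta_0$ be the corresponding translate restricted to $x\ge x_0$. For a family $(u_m)$ put
$$
(\mathcal Ru)_m=-1_{[m,m+1]}\big([L,\zeta_{m-1}]u_{m-1}+[L,\zeta_{m+1}]u_{m+1}\big),
$$
omitting the first term for $m=0$. Here $[L,\zeta]=-h^2(2\zeta'\partial_x+\zeta'')$. By (17) and the bound $\mu_{m\pm1,k,l}\le2^{3n_m}\mu_{mkl}$, for small $h$ we have
$$
\|\mathcal Ru\|_Y\le\sum_me^{-cn_m/h}\|u_m\|_{X_m}.
$$

With $q(F)$ and $g(F)$ from Lemma 9, consider the equation
$$
F=\mathcal Ru^0+\mathcal Rg(F)+q(F)g(F)\qquad\text{in }Y. \tag{25}
$$
The constant term and the linear term on the right have norms $O(e^{-c_1/h})$ for some $c_1>0$. By (18), the last term comes from a bilinear map of norm $O(1/h)$. For small $h$ the right-hand side is therefore a contraction of the ball of radius $e^{-c_1/(2h)}$.

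Let $F$ be the fixed point. By Lemma 9, $q=q(F)$ is smooth, and $\varrho:=\rho_0+q\ge\frac12$ for small $h$. We now fix $h$.

By (19) and (25), the functions $u_m=u_m^0+g_m$ satisfy $(L-q)u_m=(\mathcal Ru)_m$. Since $\zeta_m=1$ on the support of $(\mathcal Ru)_m$, the locally finite sum $U=\sum\zeta_mu_m$ satisfies
$$
(L-q)U=\sum_m(\mathcal Ru)_m+\sum_m[L,\zeta_m]u_m=0\qquad\text{for }x>x_0 .
$$
It vanishes at $x=x_0$, and it is smooth by elliptic regularity. It is nonzero, because $U=u_0^0+g_0$ near $x=\frac12$ and $\|g_0\|_{X_0}$ is small. From the definition of the weights, $w_m\lesssim\exp(-c2^m)$ on $J_m$. Hence $|U|+|\nabla U|\lesssim\exp(-c2^x)$.

It remains to remove the density. In the new variable $\pi(x-x_0)$, still denoted by $x$, the equation reads
$$
-\operatorname{div}(a_1\nabla U)=\varrho U .
$$
Here $a_1$ is diagonal, $a_1$ and $\varrho$ are $2\pi$-periodic, and $\varrho$ is even in $y$ and in $z$. Let $\varrho_1(y,z)$, $\varrho_2(z)$ and $E$ be the averages of $\varrho$ over $x$, over $(x,y)$ and over the cell. The Knothe map
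$$
\Phi(x,y,z)=\Big(\int_0^x\frac{\varrho(t,y,z)}{\varrho_1(y,z)}\,dt,\ \int_0^y\frac{\varrho_1(t,z)}{\varrho_2(z)}\,dt,\ \int_0^z\frac{\varrho_2(t)}{E}\,dt\Big)
$$
is a smooth diffeomorphism with $\Phi-\mathrm{id}$ periodic and $\det D\Phi=\varrho/E$. It preserves the half-space $x\ge0$. By evenness it also preserves the planes $y\in\pi\mathbb Z$ and $z\in\pi\mathbb Z$. The functions
$$
a=\frac{D\Phi\,a_1D\Phi^T}{\det D\Phi}\circ\Phi^{-1},\qquad u=U\circ\Phi^{-1}
$$
have the stated properties. ∎

### 4.4. Growth of the cost

**Theorem 11.** *Let $d\ge3$ and $\rho=1$. There is a smooth, symmetric, positive definite periodic matrix field $a$ with the following property. Let $\Omega=(0,\pi)^d$ or $\Omega=(0,\pi)\times\mathbb T^{d-1}$, and let $\omega\subset\{x_1>\delta\}$ with $0<\delta<\pi$. Then there is $c>0$ such that, for every $T>0$, the bound (4) holds for all sufficiently large integers $1/\varepsilon$.*

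*Proof.* Take $a$ and $u$ from Proposition 10, and extend $a$ by the identity in the remaining variables. Let $\zeta$ be smooth, with $\zeta=1$ on $[0,\delta/2]$ and $\zeta=0$ on $[\delta,\pi]$. For $1/\varepsilon\in\mathbb N$ put
$$
v(x)=\zeta(x_1)\,u\Big(\frac{x_1}\varepsilon,\frac{x_2}\varepsilon,\frac{x_3}\varepsilon\Big)\prod_{j>3}\sin x_j,\qquad E_\varepsilon=E\varepsilon^{-2}+d-3 .
$$
Then $v$ vanishes on $\partial\Omega$ and on $\omega$, and $\|v\|\gtrsim\varepsilon^{1/2}$. The residual $(A-E_\varepsilon)v$ is supported in $x_1\ge\delta/2$. Hence, for some $c_2>0$ and small $\varepsilon$,
$$
\|(A-E_\varepsilon)v\|\le\exp(-e^{c_2/\varepsilon})\|v\| .
$$

Suppose that $f$ drives $\theta_0=v$ to $\theta(T)=0$. Since $v=0$ on $\omega$,
$$
\frac d{dt}\big(e^{E_\varepsilon t}(\theta,v)\big)=-e^{E_\varepsilon t}\big(\theta,(A-E_\varepsilon)v\big).
$$
Integrate over $(0,T)$ and use $\|\theta(t)\|\le\|v\|+\sqrt T\|f\|$. This gives
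$$
\|v\|\le T\exp\big(E_\varepsilon T-e^{c_2/\varepsilon}\big)\big(\|v\|+\sqrt T\|f\|\big).
$$
As $E_\varepsilon=O(\varepsilon^{-2})$, the bound (4) follows for any $c<c_2$. ∎

## References

1. G. Alessandrini, L. Escauriaza, Null-controllability of one-dimensional parabolic equations, ESAIM Control Optim. Calc. Var. 14 (2008).
2. S. Armstrong, T. Kuusi, C. Smart, Large-scale analyticity and unique continuation for periodic elliptic equations, Comm. Pure Appl. Math. 76 (2023).
3. A. Bensoussan, J.-L. Lions, G. Papanicolaou, *Asymptotic Analysis for Periodic Structures*, North-Holland, 1978.
4. E. Burman, M. Nechita, L. Oksanen, Unique continuation for the Helmholtz equation using stabilized finite element methods, J. Math. Pures Appl. 129 (2019).
5. E. Burman, L. Oksanen, J. Preuss, Z. Zhao, Unique continuation for the wave equation: the stability landscape, arXiv:2510.20359.
6. D. Dos Santos Ferreira, C. Kenig, M. Salo, G. Uhlmann, Limiting Carleman weights and anisotropic inverse problems, Invent. Math. 178 (2009).
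7. N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, J. Math. Sci. 106 (2001).
8. A. Fursikov, O. Imanuvilov, *Controllability of Evolution Equations*, Lecture Notes Series 34, Seoul National University, 1996.
9. C. Kenig, J. Zhu, Propagation of smallness in elliptic periodic homogenization, SIAM J. Math. Anal. 53 (2021).
10. S. Krymskii, A. Logunov, F. Pagano, preprint on doubly exponentially decaying solutions of elliptic equations in a cylinder.
11. G. Lebeau, L. Robbiano, Contrôle exact de l'équation de la chaleur, Comm. Partial Differential Equations 20 (1995).
12. F. Lin, Z. Shen, Uniform boundary controllability and homogenization of wave equations, J. Eur. Math. Soc. 24 (2022).
13. A. López, E. Zuazua, Uniform null-controllability for the one-dimensional heat equation with rapidly oscillating periodic density, Ann. Inst. H. Poincaré Anal. Non Linéaire 19 (2002).
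14. Q. Lü, Y. Wang, From continuous to fully discrete Carleman estimates: a transfer principle for parabolic schemes, arXiv:2610.02983.
15. V. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, Mat. Sb. 182 (1991).
16. K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with Hölder continuous coefficients, Arch. Rational Mech. Anal. 54 (1974).
17. A. Pliś, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, Bull. Acad. Polon. Sci. 11 (1963).
18. E. Zuazua, Approximate controllability for linear parabolic equations with rapidly oscillating coefficients, Control Cybernet. 23 (1994).
19. E. Zuazua, Controllability and observability of partial differential equations: some results and open problems, in *Handbook of Differential Equations: Evolutionary Equations*, vol. 3, Elsevier, 2007.
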